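\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\cube}{\{-1,1\}^n}
\newcommand{\M}{\mathcal{M}}
\newcommand{\mn}{\medskip\noindent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\artanh}{artanh}

\title{Rare Monotone Events, Halfspaces,\\ and Hypercontractivity at All Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Benjamini, Kalai and Schramm proved that a monotone event of constant probability is either noise sensitive or correlated with a halfspace. We prove a version of their theorem for events of arbitrarily small probability, at any fixed noise rate.

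Let $A\subseteq\cube$ be monotone, of measure $\alpha\le 1/2$, and let $R$ be the probability that a random point of $A$ stays in $A$ after noise. We show that for every $\eta>0$, the set $A$ has density at least $\alpha^{\eta}R$ in some halfspace of measure at least $\alpha^{C}$, where $C$ depends only on $\eta$ and on the noise rate. We also obtain a two-sided statement, which characterizes the rare monotone events that are noise sensitive on the exponential scale.

The density bound follows from a hypercontractive inequality with no restriction on the exponents. For all $1<p<q<\infty$ and $0<\rho<1$, every monotone $f\ge0$ satisfies
$\|T_\rho f\|_q\le\max_h e^{-|h|^2/C}\|f\|_{L^p(\mu_h)}$,
where $\mu_h$ is the product measure with mean $h$ and $C=C(p,q,\rho)$. Our main tool is an entropy inequality, which also gives a dimension-free mean-field bound for the upper tails of monotone Lipschitz functions.
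\end{abstract}

\section{Introduction}

Which subsets of the discrete cube survive a random perturbation of the coordinates? Halfspaces, that is, sets of the form $\{x: a\cdot x>s\}$, are the basic examples. A theorem of Benjamini, Kalai and Schramm~\cite{BKS} says that for monotone sets they account for the whole phenomenon: a sequence of monotone sets is noise sensitive if and only if it is asymptotically uncorrelated with all halfspaces.

That theorem has no content when the measure $\alpha$ of the set tends to zero, since all the covariances involved are at most $\alpha$. For small sets the natural quantities are \emph{exponents} of $\alpha$, and the natural question is an inverse problem for small-set expansion.

In this paper we solve this problem for monotone sets. We show that a monotone set can fail to expand almost perfectly only if it is much denser than $\alpha$ in a halfspace of measure $\alpha^{O(1)}$. Instead of estimating Fourier coefficients, we study the maximizers of a variational problem over all probability measures on the cube.

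Throughout, $\mu$ is the uniform measure on $\cube$, and $\mu_h$ is the product measure with mean $h$. We write $\E_h$ for expectation under $\mu_h$ and $|h|$ for the Euclidean norm. All maxima over $h$ are taken over $[0,1]^n$, and no constant depends on $n$.

\subsection{Noise sensitivity of rare events and density in halfspaces}

Let $x$ be uniform, and obtain $y$ by resampling each coordinate of $x$ independently with probability $1-\rho$, where $0<\rho<1$. The noise operator is $T_\rho f(x)=\E[f(y)\mid x]$. For a set $A$ of measure $\alpha>0$, put
\[
R_\rho(A)=\Pr[y\in A\mid x\in A].
\]
We always have $\alpha\le R_\rho(A)\le\alpha^{(1-\rho)/(1+\rho)}$; the upper bound is the small-set expansion theorem (see~\cite[Chapter~9]{OD14}).

Keller and Klein~\cite{KK19} asked for the right notion of noise sensitivity for such sets, and for its relation to halfspaces. They proved that if the first-degree Fourier weight of $A$ is $\Omega(\alpha^2\log(1/\alpha))$, then $A$ has covariance $\Omega(\alpha)$ with a halfspace. For monotone $A$, they reached the same conclusion when $R_\rho(A)\ge(1+\Omega(1))\alpha$ already at $\rho=c/\log(1/\alpha)$. These are strong hypotheses, and they showed that the conclusion is false at small noise rates~\cite[Section~9.4]{KK19}. Their example is a union of $1/\alpha$ subcubes of measure $\alpha^2$, on disjoint sets of coordinates. It is very stable, but its covariance with every halfspace is $o(\alpha)$. For fixed $\rho$, combining~\cite{KK19} with the quantitative theorem of Keller and Kindler~\cite{KKi} gives only a covariance bounded below by a large power of $\alpha$.

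The set in this example does contain a halfspace of measure $\alpha^2$. Our first result shows that density in a halfspace is a conclusion that holds in general.

\begin{theorem}\label{thm:main}
Let $\rho,\eta\in(0,1)$. There is $C\le(2/\eta)^{O(1/(1-\rho))}$ such that for every monotone set $A$ of measure $\alpha\in(0,1/2]$, some halfspace $H$ satisfies
\[
\mu(H)\ge\alpha^{C}\qquad\text{and}\qquad \mu(A\mid H)\ge\alpha^{\eta}R_\rho(A).
\]
\end{theorem}

Thus, knowing that $y$ lies in one fixed halfspace predicts the event $y\in A$ almost as well as knowing that $y$ is a noisy copy of a point of $A$. For constant $\alpha$ and small $\eta$, we recover the fact that a monotone set which is not noise sensitive correlates with a halfspace. Monotonicity cannot be dropped, by an example of Mossel and Neeman~\cite{MN}. For small $\eta$ and $1-\rho$, the bound on $C$ is optimal up to the constant in the exponent (Example~\ref{ex}).

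\subsubsection{A characterization}

The quantity $R_\rho(A)$ may overlook a stable subset that makes up a tiny fraction of $A$. To get a converse we use the Dirichlet eigenvalue
\[
\lambda_\rho(A)=\max\bigl\{\langle\psi,T_\rho\psi\rangle:\ \|\psi\|_2=1,\ \psi=0\text{ outside }A\bigr\}\ \ge\ R_\rho(A).
\]
It governs the probability of remaining in $A$ during many successive applications of the noise. We bound it on both sides in terms of product measures.

\begin{theorem}\label{thm:spectral}
Let $A$ be a nonempty monotone set, let $\rho=e^{-t}$ with $t>0$, and let $\eps\in(0,1]$. Then
\[
\lambda_\rho(A)\ge\max_h\ \mu_h(A)\,e^{-(e^t-1)|h|^2/2}
\qquad\text{and}\qquad
\lambda_\rho(A)^{1+4\eps/t}\le\max_h\ \mu_h(A)\exp\bigl(-\tfrac14e^{-14/\eps}|h|^2\bigr).
\]
\end{theorem}

\begin{corollary}\label{cor:iff}
For a sequence of nonempty monotone sets $A_m$ of measures $\alpha_m\to0$, the following are equivalent.

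\mn{\rm(a)} For every fixed $\rho\in(0,1)$, we have $\lambda_\rho(A_m)=\alpha_m^{1-o(1)}$.

\mn{\rm(b)} For every fixed $C>0$, the largest density of $A_m$ in a halfspace of measure at least $\alpha_m^C$ is $\alpha_m^{1-o(1)}$.
\end{corollary}

\subsubsection{Small noise rates}

O'Donnell~\cite[Theorem~3.10.4]{OD03} showed that a halfspace of measure $\alpha$ retains most of its mass when the noise rate is a small multiple of $1/\log(1/\alpha)$. This is the property for which the example of~\cite{KK19} rules out a covariance statement. We prove the following converse to O'Donnell's theorem.

\begin{corollary}\label{cor:small}
Let $K\ge1$ and $\eta\in(0,1)$. Let $A$ be monotone, of measure $\alpha\in(0,1/2]$, and suppose that $R_\rho(A)\ge1/2$ for $\rho=\exp(-1/(K\log(1/\alpha)))$. Then some halfspace $H$ satisfies $\mu(H)\ge\alpha^{C}$ and $\mu(A\mid H)\ge\alpha^\eta/4$, where $C=e^{O(K/\eta)}$.
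\end{corollary}

The exponential dependence on $K$ is necessary. Density increments of this kind were conjectured by Kahn and Kalai~\cite{KaKa} for monotone sets with small \emph{edge boundary}, with subcubes in place of halfspaces; see also~\cite{KLLM}. Our hypothesis allows an arbitrarily large edge boundary, and Hamming balls show that subcubes would not suffice here.

\subsection{Hypercontractivity for monotone functions}

The inequality $\|T_\rho f\|_q\le\|f\|_p$ holds exactly in the range $\rho^2\le(p-1)/(q-1)$~\cite{Bon,Gro}. Outside this range it fails for the densities of product measures with small biases. We show that among monotone functions, product measures are the only obstruction.

\begin{theorem}\label{thm:hyper}
Let $1<p<q<\infty$ and $0<\rho<1$. Every monotone $f\colon\cube\to[0,\infty)$ satisfies
\[
\|T_\rho f\|_q\le\max_h\ e^{-|h|^2/C}\,\|f\|_{L^p(\mu_h)},
\qquad\text{where}\quad C=4e^{14}q^2\Bigl(\frac{q-1}{p-1}\Bigr)^{14/\log(1/\rho)}.
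\]
\end{theorem}

The global hypercontractive inequalities of Keevash, Lifshitz, Long and Minzer~\cite{KLLM} and of Keller, Lifshitz and Marcus~\cite{KLM} have a similar form. There, restrictions of coordinates are the obstruction to recovering the classical inequality on general product spaces, at small $\rho$. Theorem~\ref{thm:hyper} concerns only the uniform measure, but goes arbitrarily far beyond the classical range. Polyanskiy and Samorodnitsky~\cite{PS} enlarged that range under a different hypothesis, that the support of $f$ is exponentially small in $n$.

\subsection{Chernoff inequalities for monotone functions}

Let $\partial_iF(x)=\frac12\bigl(F(x^{i\to1})-F(x^{i\to-1})\bigr)$. The Gibbs variational principle gives the mean-field lower bound $\log\E e^F\ge\max_h\{\E_hF-|h|^2\}$. Chatterjee and Dembo~\cite{CD} and Eldan~\cite{Eld} proved mean-field upper bounds with the exact entropy of $\mu_h$, and with an error that depends on the complexity of the set of gradients of $F$. For monotone $F$ we need no assumption on this complexity, at the price of a constant factor in the entropy.

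\begin{theorem}\label{thm:mf}
Let $F\colon\cube\to\R$ be monotone, with $\sum_i(\partial_iF)^2\le\sigma^2$ everywhere. For every $\eps\in(0,1]$,
\[
\log\E e^{F}\le\max_h\bigl\{\E_hF-e^{-16/\eps}|h|^2\bigr\}+3\eps\sigma^2 .
\]
In particular, if $0<\delta\le e^{-16}$ and $\E_hF-\E F\le\delta\sigma|h|$ for all $h$, then for all $u\geq 0$,
\[
\Pr[F\ge\E F+u]\le\exp\Bigl(-\frac{u^2\log(1/\delta)}{200\sigma^2}\Bigr).
\]
\end{theorem}

The last assertion extends the logarithmic gain in Talagrand's variance bound~\cite{Tal} to the whole upper tail. Theorem~\ref{thm:mf} also has a geometric consequence. A standard Gaussian vector is typically within distance $O(\sqrt L)$ of any set of probability $e^{-L}$. If the set is monotone, a deterministic translation of comparable length removes all but a small part of this distance.

\begin{corollary}\label{cor:gauss}
Let $\Gamma$ be a standard Gaussian vector in $\R^d$, and let $A\subseteq\R^d$ be a monotone Borel set with $\Pr[\Gamma\in A]=e^{-L}$, where $L>0$. For every $\eps\in(0,1]$ there is $y\in\R^d$ with $|y|\le2e^{8/\eps}\sqrt L$ and $\E\dist(\Gamma+y,A)\le4\sqrt{\eps L}$.
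\end{corollary}

\subsection{An entropy inequality}

For a probability measure $\nu$ on $\cube$ and $X\sim\nu$, let
\[
J(\nu)=\sum_i\E\bigl[\E[X_i\mid X_{-i}]^2\bigr],
\]
where $X_{-i}$ is $X$ with its $i$th coordinate deleted. This is a discrete Fisher information. A form of the logarithmic Sobolev inequality states that $\E_\nu g\le J(\nu)+\log\E e^g$ for every $g$. Our results rest on the fact that for monotone $g$, the coefficient of $J(\nu)$ can be made arbitrarily small.

\begin{theorem}\label{thm:entropy}
For every probability measure $\nu$, every monotone $g\colon\cube\to\R$ and every $\eps\in(0,1]$,
\[
\E_\nu g\le\eps J(\nu)+\max_h\bigl\{\log\E_he^g-\tfrac14e^{-14/\eps}|h|^2\bigr\}.
\]
\end{theorem}

To prove it, we optimize jointly over $\nu$ and a reference product measure. The optimal $\nu$ cannot be improved by splitting it into a mixture, and this forces $\nu$ itself to satisfy a logarithmic Sobolev inequality. We deduce that either $\nu$ is close to the reference measure, or one coordinate can be integrated out at no loss.

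The splitting step is modeled on Austin's decrement argument for dual total correlation~\cite{Aus18,Aus20}; mixtures play a related role in the work of Eldan, Lehec and Shenfeld~\cite{ELS}. We use the resulting logarithmic Sobolev inequality in the manner of Falik and Samorodnitsky~\cite{FS}. Theorems~\ref{thm:hyper} and~\ref{thm:mf} then follow by adapting the differentiation arguments of Gross~\cite{Gro} and of Herbst.

\subsection{Organization of the paper}

Section~\ref{sec:conv} fixes notation. Section~\ref{sec:lemmas} studies three operations on measures, which are combined in Section~\ref{sec:entropy} to prove Theorem~\ref{thm:entropy}. Section~\ref{sec:hyper} contains the proofs of Theorems~\ref{thm:hyper} and~\ref{thm:mf} and of Corollary~\ref{cor:gauss}. The results on halfspaces, and an example showing their tightness, are in Section~\ref{sec:half}.

\section{Conventions}\label{sec:conv}

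\noindent\textbf{1.} `Monotone' means nondecreasing in each coordinate. The whole cube counts as a halfspace. Logarithms are natural. Norms and inner products refer to $\mu$ unless stated otherwise.

\mn\textbf{2.} The operator $T_\rho$ multiplies the Fourier coefficient $\hat f(S)$ by $\rho^{|S|}$. It preserves monotonicity, and $\E_hT_\rho f=\E_{\rho h}f$. If $f$ is monotone, then $\E_hf$ is monotone in $h$.

\mn\textbf{3.} $D(\nu\|\pi)$ is the relative entropy, and $\Ent_\nu(v)=\E_\nu[v\log v]-\E_\nu v\log\E_\nu v$. The Gibbs inequality states that $\E_\nu g\le\log\E_\pi e^g+D(\nu\|\pi)$. We write $d(m\|h)$ for the relative entropy between the laws on $\{-1,1\}$ with means $m$ and $h$. Pinsker's inequality and the $\chi^2$ bound give
\begin{equation}\label{eq:d}
\tfrac12(m-h)^2\le d(m\|h)\le\frac{(m-h)^2}{1-h^2}.
\end{equation}

\mn\textbf{4.} For $X\sim\nu$, the law of $X_{-j}$ is $\nu_{-j}$. The symbols $\Var_j^\nu$ and $\Cov_j^\nu$ denote variance and covariance conditioned on $X_{-j}$. We set
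\[
m_i=\E_\nu[X_i\mid X_{-i}],\qquad J_i(\nu,h)=\E_\nu(m_i-h_i)^2,\qquad D_i(\nu,h)=\E_\nu\, d(m_i\|h_i),
\]
and $J(\nu,h)=\sum_iJ_i(\nu,h)$. Thus $J(\nu)=J(\nu,0)$. An $i$-edge is a pair of points that differ only in coordinate $i$. Fractions $0/0$ are read as $0$.

\mn\textbf{5.} The \emph{cost} of $h\in[0,1]^n$ is $w(h)=\sum_i\min\{h_i,\frac12\}^2$, so that $w(h)\ge|h|^2/4$. We call $h$ \emph{admissible} if every $h_i$ lies in $[0,\frac12]\cup\{1\}$.

\section{Three Lemmas on Measures}\label{sec:lemmas}

In this section $h\in[0,\frac12]^n$ is fixed. We examine how the functional
\[
G(\nu,h)=2J(\nu,h)-D(\nu\|\mu_h)
\]
changes when we delete a coordinate, move mass upwards, or split $\nu$ into a mixture.

\subsection{Deleting a coordinate}

Define $V_j(\nu)=\sum_i\E_\nu\Var^\nu_j(m_i)$.

\begin{lemma}\label{lem:delete}
For every probability measure $\nu$ and every $j$, the following hold.

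\mn{\rm(a)} $D(\nu\|\mu_h)\le\sum_iD_i(\nu,h)\le\frac43J(\nu,h)$. In particular, $0\le G(\nu,h)\le2J(\nu,h)$.

\mn{\rm(b)} $G(\nu,h)\ge G(\nu_{-j},h_{-j})+2V_j(\nu)$.
\end{lemma}

\begin{proof}
By the chain rule, $D(\nu\|\mu_h)=\sum_i\E_\nu\, d(\E_\nu[m_i\mid X_1,\dots,X_{i-1}]\,\|\,h_i)$. By convexity, the $i$th term is at most $D_i$, and $D_i\le\frac43J_i$ by~\eqref{eq:d}. This gives (a).

For $i\ne j$, the conditional mean of $X_i$ under $\nu_{-j}$ is $\E_\nu[m_i\mid X_{-\{i,j\}}]$. Therefore
\[
J_i(\nu,h)-J_i(\nu_{-j},h_{-j})=\E_\nu\Var(m_i\mid X_{-\{i,j\}})\ge\E_\nu\Var_j^\nu(m_i).
\]
Also $\Var_j^\nu(m_j)=0$. The chain rule gives
\begin{equation}\label{eq:chain}
D(\nu\|\mu_h)=D(\nu_{-j}\|\mu_{h_{-j}})+D_j(\nu,h).
\end{equation}
Hence $G(\nu,h)-G(\nu_{-j},h_{-j})\ge2V_j+2J_j-D_j\ge2V_j$.
\end{proof}

\subsection{Moving mass upwards}

\begin{lemma}\label{lem:compress}
Suppose that $\nu(m_i<h_i)>0$ for some $i$. Then there is a probability measure $\tilde\nu$ such that $G(\tilde\nu,h)<G(\nu,h)$, and $\E_{\tilde\nu}g\ge\E_\nu g$ for every monotone $g$.
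\end{lemma}

\begin{proof}
Let $\tilde\nu$ have the same marginal $\nu_{-i}$, and conditional mean $\max\{m_i,h_i\}$ in coordinate $i$. Mass has only moved upwards, so $\E_{\tilde\nu}g\ge\E_\nu g$. Put $\Delta=\E_\nu[(m_i-h_i)^2\one_{m_i<h_i}]>0$. Then $J_i$ drops by $\Delta$. By~\eqref{eq:d} and~\eqref{eq:chain}, the relative entropy drops by at most $\frac43\Delta$. It thus suffices to show that $J_j$ does not increase for $j\ne i$.

We have $J_j=\E_\nu(X_j-h_j)^2-\E_\nu\Var_j^\nu(X_j)$, and the first term is unchanged. A $j$-edge whose endpoints have masses $u,v$ contributes to $\E_\nu\Var^\nu_j(X_j)$ the amount
\[
\frac{4uv}{u+v}=\int_0^\infty\min\{u,sv\}\,\frac{8\,ds}{(1+s)^3}.
\]
Fix all coordinates except $i$ and $j$. Let $a,b\in\R_{\ge0}^2$ list the masses on the two resulting $i$-edges, with $x_j=1$ and $x_j=-1$ respectively. This square contributes $\int_0^\infty 8\|a\wedge sb\|_{\ell_1}(1+s)^{-3}ds$, where $\wedge$ is the coordinatewise minimum. Passing to $\tilde\nu$ replaces $a,b$ by $Pa,Pb$, where
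\[
P(a_+,a_-)=\Bigl(\max\bigl\{a_+,\tfrac{1+h_i}2(a_++a_-)\bigr\},\ \min\bigl\{a_-,\tfrac{1-h_i}2(a_++a_-)\bigr\}\Bigr).
\]
The map $P$ is order preserving and positively homogeneous, and it preserves the sum of the coordinates. So, as in the lemma of Crandall and Tartar~\cite{CT},
\[
\|Pa\wedge sPb\|_{\ell_1}\ge\|P(a\wedge sb)\|_{\ell_1}=\|a\wedge sb\|_{\ell_1}.
\]
Integrating over $s$ and summing over the squares completes the proof.
\end{proof}

\subsection{Splitting into a mixture}

We need a two-point inequality. Let $\xi$ be a random sign that equals $\pm1$ with probability $p_\pm$, and let $u$ be a function of $\xi$ with values $u_\pm$. By Cauchy--Schwarz, $p_+p_-(u_++u_-)^2\le\E u^2$. Hence
\begin{equation}\label{eq:twopoint}
\Cov(u^2,\xi)^2=4p_+^2p_-^2(u_+-u_-)^2(u_++u_-)^2\le4\Var(u)\,\E u^2 .
\end{equation}
We record one consequence for later use; it is valid for all $h\in[0,1]^n$. If $\nu$ is proportional to $u^2\mu_h$, then $m_i-h_i=\Cov_i^{\mu_h}(u^2,x_i)/\E_h[u^2\mid x_{-i}]$, and so
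\begin{equation}\label{eq:dirichlet}
J(\nu,h)\le\frac{4}{\E_hu^2}\sum_i\E_h\Var_i^{\mu_h}(u).
\end{equation}

\begin{lemma}\label{lem:split}
Suppose that $G(\nu,h)\le\theta G(\nu_1,h)+(1-\theta)G(\nu_0,h)$ whenever $\nu=\theta\nu_1+(1-\theta)\nu_0$ is a mixture of probability measures. Then for every real function $u$,
\[
\Ent_\nu(u^2)\le8\sum_j\E_\nu\Var_j^\nu(u).
\]
\end{lemma}

\begin{proof}
We may assume that $v=u^2$ satisfies $\E_\nu v=1$. Let $0<\theta<1/\max v$, and let $Z\in\{0,1\}$ satisfy $\Pr[Z=1\mid X]=\theta v(X)$. Let $\nu_z$ be the law of $X$ given $Z=z$. Then $\nu_1=v\nu$ and $\nu=\theta\nu_1+(1-\theta)\nu_0$. For the entropy, we have
\[
\theta D(\nu_1\|\mu_h)+(1-\theta)D(\nu_0\|\mu_h)-D(\nu\|\mu_h)
=\theta D(\nu_1\|\nu)+(1-\theta)D(\nu_0\|\nu)\ge\theta\Ent_\nu(v).
\]
The corresponding difference for $J_j$ is the expected conditional variance of $\E[X_j\mid X_{-j},Z]$ given $X_{-j}$. Write $\bar v=\E_\nu[v\mid X_{-j}]$. Since $Z$ takes only two values, this difference equals
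\[
\E\,\frac{\Cov(Z,X_j\mid X_{-j})^2}{\Var(Z\mid X_{-j})}
=\E_\nu\frac{\theta\Cov_j^\nu(v,X_j)^2}{\bar v(1-\theta\bar v)}
\le\frac{4\theta}{1-\theta\max v}\,\E_\nu\Var_j^\nu(u),
\]
where we used~\eqref{eq:twopoint}. By hypothesis, the difference for the entropy is at most twice the difference for $J$. Divide by $\theta$ and let $\theta\to0$.
\end{proof}

\section{Proof of the Entropy Inequality}\label{sec:entropy}

We prove a version of Theorem~\ref{thm:entropy} in which the reference measure may vary. Theorem~\ref{thm:entropy} follows by taking $h=0$ and $c=e^{-14/\eps}$, and using $w(k)\ge|k|^2/4$.

\begin{theorem}\label{thm:general}
Let $\eps\in(0,1]$ and $0<c\le e^{-14/\eps}$. For a monotone $g\colon\cube\to\R$, put
\[
\M(g)=\max_{k\in[0,1]^n}\{\log\E_ke^g-c\,w(k)\}.
\]
Then for every probability measure $\nu$ and every $h\in[0,\frac12]^n$,
\[
\E_\nu g-\eps J(\nu,h)-2c\,w(h)\le\M(g).
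\]
\end{theorem}

\begin{proof}
Since $G\le2J$, it is enough to prove that
\[
\Psi_g(\nu,h):=\E_\nu g-\frac\eps2G(\nu,h)-2c\,w(h)\le\M(g).
\]
We use induction on $n$; for $n=0$ both sides equal $g$. The function $\Psi_g$ is continuous on its compact domain. (For $J$, this can be seen from the formula in the proof of Lemma~\ref{lem:compress}.) We may therefore assume that $(\nu,h)$ is a maximizer. There are three cases.

\mn\textbf{Case 1: $h_j=\frac12$ for some $j$.} Let $g'$ be the restriction of $g$ to $x_j=1$. Then $\E_\nu g\le\E_{\nu_{-j}}g'$. By Lemma~\ref{lem:delete}(b) and the induction hypothesis,
\[
\Psi_g(\nu,h)\le\Psi_{g'}(\nu_{-j},h_{-j})-\frac c2\le\M(g')-\frac c4\le\M(g).
\]
The last inequality is obtained by taking $k_j=1$ in the definition of $\M(g)$.

\mn\textbf{Case 2: $D_j(\nu,h)\le\eps V_j(\nu)$ for some $j$.} Let $g'=\log\E_h[e^g\mid x_{-j}]$, which is a monotone function of $n-1$ variables. The Gibbs inequality on each $j$-edge gives $\E_\nu g\le\E_{\nu_{-j}}g'+D_j$. By Lemma~\ref{lem:delete}(b) and the induction hypothesis,
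\[
\Psi_g(\nu,h)\le\Psi_{g'}(\nu_{-j},h_{-j})+D_j-\eps V_j-2ch_j^2\le\M(g')-ch_j^2\le\M(g).
\]
This time the last inequality is obtained by taking $k_j=h_j$.

\mn\textbf{Case 3: $h_j<\frac12$ and $D_j(\nu,h)>\eps V_j(\nu)$ for all $j$.} We show that $\nu$ is close to $\mu_h$. Put $u_i=m_i-h_i$ and $J=J(\nu,h)=\sum_i\E_\nu u_i^2$. The maximality of $(\nu,h)$ has three consequences.

First, $u_i\ge0$ on the support of $\nu$ for every $i$, by Lemma~\ref{lem:compress}.

Second, the right derivative of $\Psi_g$ with respect to $h_i$ is nonpositive. Since
\[
\frac{\partial G}{\partial h_i}=-4\E_\nu u_i+\frac{\E_\nu u_i}{1-h_i^2}\le-\frac83\E_\nu u_i,
\]
we get $\frac43\eps\,\E_\nu u_i-4ch_i\le0$. That is,
\begin{equation}\label{eq:mean}
0\le\E_\nu u_i\le3ch_i/\eps .
\end{equation}

Third, $\E_\nu g$ is linear in $\nu$, so $\nu$ satisfies the hypothesis of Lemma~\ref{lem:split}. We apply that lemma to each $u_i$, and then use the assumption of this case and Lemma~\ref{lem:delete}(a). With $B=32/(3\eps)$, this gives
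\begin{equation}\label{eq:upper}
\sum_i\Ent_\nu(u_i^2)\le8\sum_jV_j\le\frac8\eps\sum_jD_j\le BJ .
\end{equation}

On the other hand, every $u\ge0$ with $\E_\nu u>0$ satisfies
\[
\Ent_\nu(u^2)\ge\E_\nu u^2\cdot\log\frac{\E_\nu u^2}{(\E_\nu u)^2}\ge(B+1)\E_\nu u^2-e^B(\E_\nu u)^2 .
\]
The first inequality, from~\cite{FS}, is Jensen's inequality for $\log(1/u)$ under the measure proportional to $u^2\nu$. The second follows from $\log z\ge B+1-e^B/z$. The resulting bound is trivially true when $u=0$ almost surely. Summing it over the $u_i$ and using~\eqref{eq:mean} and~\eqref{eq:upper}, we obtain
\[
J\le e^B\sum_i(\E_\nu u_i)^2\le9e^Bc^2\eps^{-2}\,w(h).
\]
As $12\eps^{-2}\le e^{3/\eps}$ and $B+3/\eps\le14/\eps$, it follows that $D(\nu\|\mu_h)\le\frac43J\le c\,w(h)$. Finally, by $G\ge0$ and the Gibbs inequality,
\[
\Psi_g(\nu,h)\le\log\E_he^g+D(\nu\|\mu_h)-2c\,w(h)\le\log\E_he^g-c\,w(h)\le\M(g).\qedhere
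\]
\end{proof}

The next lemma says that relative to an optimally chosen product measure, a monotone density satisfies a logarithmic Sobolev inequality with a small constant.

\begin{lemma}\label{lem:lsi}
Let $f>0$ be monotone, let $\eps\in(0,1]$, and let $0<c\le e^{-14/\eps}$. The function $h\mapsto\log\E_hf-c\,w(h)$ has an admissible maximizer. For any such maximizer $h$, the measure $\nu=f\mu_h/\E_hf$ satisfies
\[
D(\nu\|\mu_h)\le\eps J(\nu,h)+c\,w(h).
\]
\end{lemma}

\begin{proof}
Raising a coordinate $h_i>\frac12$ to $1$ leaves the cost unchanged and does not decrease $\E_hf$. So an admissible maximizer exists. The coordinates with $h_i=1$ contribute nothing to $D$ or to $J$. Fix them to $1$, and let $f',h'$ be the resulting function and vector in the remaining coordinates. Then $h'$ is a maximizer for $f'$, so $\M(\log f')=\log\E_hf-c\,w(h')$. Since $\E_\nu\log f=D(\nu\|\mu_h)+\log\E_hf$, Theorem~\ref{thm:general} gives $D(\nu\|\mu_h)\le\eps J(\nu,h)+c\,w(h')$.
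\end{proof}

\section{Hypercontractivity and Chernoff Inequalities}\label{sec:hyper}

Both proofs in this section use the following observation. Let $\Phi(t,h)$ be continuous on $[a,b]\times[0,1]^n$ and differentiable in $t$, and let $N(t)=\max_h\Phi(t,h)$. Suppose that for each $t$, some maximizer $h$ satisfies $\partial_t\Phi(t,h)\le\beta$. Then
\begin{equation}\label{eq:envelope}
N(b)\le N(a)+\beta(b-a).
\end{equation}
Indeed, $N$ is continuous, and $N(t)-N(t-\delta)\le\Phi(t,h)-\Phi(t-\delta,h)$ for that maximizer. So the upper left Dini derivative of $N$ is everywhere at most $\beta$.

\subsection{Proof of Theorem~\ref{thm:hyper}}

By continuity we may assume that $f>0$. Set
\[
\tau=\log\frac1\rho,\qquad\kappa=\frac1\tau\log\frac{q-1}{p-1},\qquad\eps=\frac1{1+\kappa},\qquad\gamma=\frac{e^{-14/\eps}}{q^2}.
\]
For $t\in[0,\tau]$, let $r=r(t)=1+(p-1)e^{\kappa t}$, which increases from $p$ to $q$. Let $f_t=T_{e^{-t}}f$, and define
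\[
\Phi(t,h)=\frac1r\log\E_hf_t^r-\gamma r\,w(h).
\]
Fix $t$. We apply Lemma~\ref{lem:lsi} to $f_t^r$ with $c=\gamma r^2$. It provides a maximizer $h$ of $\Phi(t,\cdot)$ such that the measure $\nu\propto f_t^r\mu_h$ satisfies $D(\nu\|\mu_h)\le\eps J(\nu,h)+\gamma r^2w(h)$. At this $h$,
\begin{equation}\label{eq:derivative}
\partial_t\Phi=\frac{r'}{r^2}D(\nu\|\mu_h)-\gamma r'w(h)+\frac{\E_h[f_t^{r-1}\partial_tf_t]}{\E_hf_t^r}
\le\frac{\eps r'}{r^2}J(\nu,h)+\frac{\E_h[f_t^{r-1}\partial_tf_t]}{\E_hf_t^r}.
\end{equation}
The noise resamples from $\mu$ rather than from $\mu_h$, but for monotone functions this only helps:
\[
\partial_tf_t=-\sum_ix_i\,\partial_if_t\le-\sum_i(x_i-h_i)\,\partial_if_t=-\sum_i\bigl(f_t-\E_h[f_t\mid x_{-i}]\bigr).
\]
We now use the standard inequality $(a^{r-1}-b^{r-1})(a-b)\ge\frac{4(r-1)}{r^2}(a^{r/2}-b^{r/2})^2$, which follows by applying Cauchy--Schwarz to $\int_b^az^{r/2-1}dz$. Together with~\eqref{eq:dirichlet}, it gives
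\begin{align*}
-\E_h[f_t^{r-1}\partial_tf_t]&\ge\sum_i\E_h\Cov_i^{\mu_h}(f_t^{r-1},f_t)\\
&\ge\frac{4(r-1)}{r^2}\sum_i\E_h\Var_i^{\mu_h}(f_t^{r/2})\ \ge\ \frac{r-1}{r^2}\,J(\nu,h)\,\E_hf_t^r .
\end{align*}
Since $\eps r'=\eps\kappa(r-1)\le r-1$, the right side of~\eqref{eq:derivative} is nonpositive. By~\eqref{eq:envelope},
\[
\log\|T_\rho f\|_q=\Phi(\tau,0)\le N(\tau)\le N(0)\le\max_h\Bigl\{\log\|f\|_{L^p(\mu_h)}-\frac\gamma4|h|^2\Bigr\}.
\]
The constant $C$ in the statement equals $4/\gamma$. \qed

\subsection{Proof of Theorem~\ref{thm:mf} and Corollary~\ref{cor:gauss}}

\begin{proof}[Proof of Theorem~\ref{thm:mf}]
For $s>0$ and an admissible $h$, let $\nu\propto e^{sF}\mu_h$. If $h_i<1$, then $m_i=\tanh(\artanh h_i+s\,\partial_iF)$, and if $h_i=1$, then $m_i=1$. In both cases $|m_i-h_i|\le s\,\partial_iF$. Hence
\begin{equation}\label{eq:herbst}
J(\nu,h)\le s^2\sigma^2,\qquad\text{while}\qquad\frac{d}{ds}\Bigl(\frac1s\log\E_he^{sF}\Bigr)=\frac{D(\nu\|\mu_h)}{s^2}.
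\end{equation}
Let $\gamma=e^{-14/\eps}$ and $\Phi(s,h)=\frac1s\log\E_he^{sF}-\gamma s\,w(h)$, for $s\in[\eps,1]$. By Lemma~\ref{lem:lsi} with $c=\gamma s^2$, an admissible maximizer satisfies $\partial_s\Phi\le\eps\sigma^2$. Thus $\log\E e^F\le N(1)\le N(\eps)+\eps\sigma^2$.

For every admissible $h$ we also have $D\le\frac43J$, by Lemma~\ref{lem:delete}(a) applied to the coordinates with $h_i<1$. Integrating~\eqref{eq:herbst} over $(0,\eps)$ gives $\frac1\eps\log\E_he^{\eps F}\le\E_hF+\frac43\eps\sigma^2$. Therefore
\[
\log\E e^F\le\max_h\Bigl\{\E_hF-\frac{\eps\gamma}4|h|^2\Bigr\}+\frac73\eps\sigma^2.
\]
The first assertion follows, because $\eps/4\ge e^{-2/\eps}$.

For the second, apply the first to $s(F-\E F)$, where $s>0$, with $\eps=16/\log(1/\delta)$. We get
\[
\log\E e^{s(F-\E F)}\le s^2\sigma^2\Bigl(\frac\delta4+3\eps\Bigr)\le\frac{50s^2\sigma^2}{\log(1/\delta)}.
\]
Now use Markov's inequality and optimize over $s$.
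\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
We claim that every monotone $\sigma$-Lipschitz function $F\colon\R^d\to\R$ satisfies
\begin{equation}\label{eq:gauss}
\log\E e^{F(\Gamma)}\le\max_{y\in\R^d}\bigl\{\E F(\Gamma+y)-e^{-16/\eps}|y|^2\bigr\}+3\eps\sigma^2 .
\end{equation}
By mollifying, we may assume that $F$ has bounded second derivatives. Divide $dm$ signs into $d$ blocks of size $m$, and let $S_m\in\R^d$ be the vector of block sums divided by $\sqrt m$. Theorem~\ref{thm:mf} applies to $F(S_m)$ with $\sigma^2+o(1)$ in place of $\sigma^2$, as $m\to\infty$.

We have $|\E_hS_m|\le|h|$ and $|\E_hF(S_m)-F(0)|\le\sigma(|h|+\sqrt d)$. So the maximizers $h=h^{(m)}$ have bounded norms. Along a subsequence, $\E_hS_m$ converges to some $y$ with $|y|\le\liminf|h^{(m)}|$. Under $\mu_h$, each coordinate of $S_m$ has variance $1-O(1/m)$. The central limit theorem and uniform integrability give $\E_hF(S_m)\to\E F(\Gamma+y)$ and $\E e^{F(S_m)}\to\E e^{F(\Gamma)}$. This proves~\eqref{eq:gauss}.

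Now take $F=-\sigma\dist(\cdot,A)$ with $\sigma^2=L/\eps$. The left side of~\eqref{eq:gauss} is at least $-L$. Hence some $y$ satisfies $\sigma\,\E\dist(\Gamma+y,A)+e^{-16/\eps}|y|^2\le4L$, which gives both bounds.
\end{proof}

\section{Noise Resistance and Density in a Halfspace}\label{sec:half}

In this section $\alpha=\mu(A)$ and $L=\log(1/\alpha)$.

\subsection{Halfspaces versus product measures}

For our purposes, conditioning on a halfspace and passing to a product measure are interchangeable.

\begin{lemma}\label{lem:half}
{\rm(a)} For every set $A$, every $h\in[0,1]^n$ and every $\delta\in(0,1)$, there is a halfspace $H$ with $\mu(H)\ge\delta^2e^{-|h|^2}$ and $\mu(A\mid H)\ge\mu_h(A)-\delta$.

\mn{\rm(b)} For every nonempty halfspace $H$, there is $h\in[0,1]^n$ with $|h|\le2+\sqrt{2\log(1/\mu(H))}$ such that $\mu(A\mid H)\le4e^{3|h|}\mu_h(A)$ for every monotone set $A$.
\end{lemma}

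\begin{proof}
Let $\ell_h(x)=\prod_i(1+h_ix_i)$ be the density of $\mu_h$. Note that $\E\ell_h^2\le e^{|h|^2}$.

\mn(a) If $\mu_h(A)\le\delta$, take the whole cube. Otherwise, consider the sets $H_s=\{\ell_h>s\}$ for $s\ge0$. They are halfspaces, in which the coordinates with $h_i=1$ receive sufficiently large weights. Let $s_0$ be the least $s\geq 0$ with $\mu(H_s)<\delta^2e^{-|h|^2}$. By Cauchy--Schwarz, $\int_{s_0}^\infty\mu(H_s)\,ds\le\E[\ell_h\one_{H_{s_0}}]\le\delta$. Therefore
\[
\mu_h(A)-\delta\le\int_0^{s_0}\mu(A\mid H_s)\,\mu(H_s)\,ds.
\]
Since $\int_0^\infty\mu(H_s)\,ds=1$, some $H_s$ with $s<s_0$ is as required.

\mn(b) If $\mu(H)\ge\frac12$, take $h=0$. Otherwise, let $a$ be the weight vector of $H$, and put $k_i=\tanh(\beta a_i)$. As $\beta\to\infty$ we have $\mu_k(H)\to1$, so we can choose $\beta>0$ with $\mu_k(H)=\frac12$. The function $Y=\log\ell_k$ differs from $\beta\,a\cdot x$ by a constant. Under $\mu_k$, its mean is $D=D(\mu_k\|\mu)\ge|k|^2/2$, and its variance is $\sum_i(\beta a_i/\cosh(\beta a_i))^2\le|k|^2$.

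We have $H=\{Y>s\}$, where $s$ is a median of $Y$ under $\mu_k$. A median lies within one standard deviation of the mean, so $s\ge D-|k|$. By Chebyshev's inequality, $\mu_k(s<Y\le D+2|k|)\ge\frac14$. It follows that
\[
\mu(H)\ge\tfrac14e^{-D-2|k|}\qquad\text{and}\qquad\mu(A\cap H)\le e^{-D+|k|}\mu_k(A).
\]
Let $h_i=|k_i|$. Then $\mu_k(A)\le\mu_h(A)$, which gives the bound on $\mu(A\mid H)$. Taking $A$ to be the whole cube gives $|h|^2/2-|h|\le\log(1/\mu(H))$, and hence the bound on $|h|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Take $p=1+\eta/4$ and $q=5/\eta$, and let $C_0$ be the constant of Theorem~\ref{thm:hyper}. Then $C_0\le(2/\eta)^{O(1/(1-\rho))}$. Write $R=R_\rho(A)$. By H\"older's inequality, $\alpha R=\langle\one_A,T_\rho\one_A\rangle\le\alpha^{1-1/q}\|T_\rho\one_A\|_q$. So Theorem~\ref{thm:hyper} provides $h$ with
\[
\alpha^{1/q}R\le e^{-|h|^2/C_0}\mu_h(A)^{1/p}.
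\]
Since $R\ge\alpha$, this implies $|h|^2\le2C_0L$ and $\mu_h(A)\ge\alpha^{p/q+p-1}R\ge\alpha^{\eta/2}R$.

Let $\delta=\eta\alpha^2/4$. As $1-\alpha^{\eta/2}\ge1-2^{-\eta/2}\ge\eta/4$, we have $\delta\le(\alpha^{\eta/2}-\alpha^\eta)R$. Lemma~\ref{lem:half}(a) now gives a halfspace $H$ with $\mu(A\mid H)\ge\alpha^\eta R$ and
\[
\mu(H)\ge(\eta/4)^2\alpha^{4+2C_0}\ge\alpha^{C},\qquad\text{where}\quad C=4+2C_0+2\log_2(4/\eta).
\]
This completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:spectral} and its corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
Write $\lambda=\lambda_\rho(A)$. For the lower bound, let $\psi=\one_A\sqrt{\ell_h}$, so that $\|\psi\|_2^2=\langle\psi,\sqrt{\ell_h}\rangle=\mu_h(A)$. We can write $\sqrt{1+h_ix_i}=a_i+b_ix_i$ with $a_i^2+b_i^2=1$ and $b_i^2\le h_i^2/2$. By Cauchy--Schwarz in the Fourier basis,
\[
\mu_h(A)^2\le\langle\psi,T_\rho\psi\rangle\prod_i(a_i^2+e^tb_i^2)\le\lambda\,\mu_h(A)\,e^{(e^t-1)|h|^2/2}.
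\]

For the upper bound, let $\psi$ attain the maximum in the definition of $\lambda$. We may assume that $\psi\ge0$. Let $\varphi=T_{\sqrt\rho}\,\psi$. Then $\E\varphi^2=\lambda$, so $\nu=\varphi^2\mu/\lambda$ is a probability measure. The numbers $\pi_S=\rho^{|S|}\hat\psi(S)^2/\lambda$ sum to $1$, and $\sum_S\pi_Se^{t|S|}=1/\lambda$. By~\eqref{eq:dirichlet} and Jensen's inequality,
\[
J(\nu)\le4\sum_S|S|\,\pi_S\le\frac4t\log\frac1\lambda .
\]
Let $g=\log T_{\sqrt\rho}\one_A$, which is finite and monotone. As $\psi$ vanishes outside $A$, Cauchy--Schwarz gives $\varphi^2\le e^g\,T_{\sqrt\rho}(\psi^2)$. Hence $\E_\nu e^{-g}\le1/\lambda$, and so $\E_\nu g\ge\log\lambda$. Moreover, $\E_he^g=\mu_{\sqrt\rho\,h}(A)\le\mu_h(A)$. Substituting these three bounds into Theorem~\ref{thm:entropy} proves the claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
Both quantities in the statement are at least $\alpha$. Suppose that (a) fails. Then for some fixed $\rho=e^{-t}$ and $\kappa\in(0,\frac13)$, we have $\lambda_\rho(A)\ge\alpha^{1-3\kappa}$ along a subsequence. Theorem~\ref{thm:spectral}, with $\eps=\min\{1,\kappa t/4\}$, gives $h$ with $\mu_h(A)\ge\alpha^{1-2\kappa}$ and $|h|^2=O(L)$. By Lemma~\ref{lem:half}(a) with $\delta=\alpha$, (b) fails.

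Conversely, suppose that $\mu(H)\ge\alpha^C$ and $\mu(A\mid H)\ge\alpha^{1-3\kappa}$ along a subsequence. For large $L$, Lemma~\ref{lem:half}(b) gives $h$ with $|h|^2\le3CL$ and $\mu_h(A)\ge\alpha^{1-2\kappa}$. Fix $t>0$ with $3C(e^t-1)/2\le\kappa$. Then $\lambda_{e^{-t}}(A)\ge\alpha^{1-\kappa}$ by Theorem~\ref{thm:spectral}, so (a) fails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
Apply Theorem~\ref{thm:spectral} with $t=1/(KL)$ and $\eps=\eta/(4K)$. We have $\lambda_\rho(A)^{1+4\eps/t}\ge2^{-1-\eta L}\ge\alpha^\eta/2$. So there is $h$ with $\mu_h(A)\ge\alpha^\eta/2$ and $|h|^2\le8e^{56K/\eta}L$. Lemma~\ref{lem:half}(a) with $\delta=\alpha^\eta/4\ge\alpha^3$ gives the assertion, with $C=6+8e^{56K/\eta}$.
\end{proof}

\subsection{A tightness example}

The dual of the tribes function shows that the dependence of $C$ on the parameters cannot be substantially improved.

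\begin{example}\label{ex}
Let $b\ge2$, $\delta=2^{-b}$ and $N=2^bM$, where the integer $M$ is large in terms of all the other parameters. Divide $Nb$ coordinates into $N$ blocks of size $b$. Let $A$ be the event that every block contains a $1$. Then $\alpha=(1-\delta)^N$ and $M\le L\le2M$. For every $h\in[0,1]^{Nb}$,
\[
\log\frac{\mu_h(A)}\alpha=\sum_{\text{blocks }I}\log\frac{1-\delta\prod_{i\in I}(1-h_i)}{1-\delta}\le2\delta\sum_ih_i\le2\sqrt{b\delta L}\,|h|.
\]
By Lemma~\ref{lem:half}(b), every halfspace $H$ with $\mu(H)\ge\alpha^C$ therefore satisfies
\begin{equation}\label{eq:example}
\mu(A\mid H)\le\alpha^{1-3\sqrt{Cb\delta}}.
\end{equation}
On the other hand, with $\kappa=((1+\rho)/2)^b$, a direct computation gives
\[
R_\rho(A)=\Bigl(1-\frac{\delta(1-\kappa)}{1-\delta}\Bigr)^N=\alpha\Bigl(1+\frac{\delta(\kappa-\delta)}{(1-\delta)^2}\Bigr)^N .
\]

The first expression is at least $1-bL(1-\rho)$. So $A$ satisfies the hypothesis of Corollary~\ref{cor:small} with $K=2b$. By~\eqref{eq:example}, the conclusion of that corollary for $\eta=\frac12$ requires $C\ge2^b/(36b)$, which is exponential in $K$.

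If $\rho\ge\frac12$, then $\kappa\ge2\delta$, and the second expression is at least $\alpha^{1-\kappa/8}$. Let $\eta$ and $1-\rho$ be small, and take $b=\lfloor\log(1/(16\eta))/(1-\rho)\rfloor$. Then $\kappa\ge e^{-b(1-\rho)}\ge16\eta$, so $\alpha^\eta R_\rho(A)\ge\alpha^{1-\eta}$. By~\eqref{eq:example}, the conclusion of Theorem~\ref{thm:main} requires
\[
C\ge\frac{\eta^2\,2^b}{9b}=(1/\eta)^{\Omega(1/(1-\rho))}.
\]
In particular, the factor $\alpha^\eta$ in that theorem cannot be removed.
\end{example}

\end{document}
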